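\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\W}{\mathfrak W}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\p}{\mathbb P}
\DeclareMathOperator{\asdim}{asdim}

\title{Quasi-isometric rigidity of arc complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the quasi-isometry type of the arc complex of a punctured surface determines the surface, with one exceptional pair. We also prove that, apart from five small surfaces, every quasi-isometry of the arc complex is at bounded distance from a homeomorphism. This fails for two of the five, and we leave the other three open. As an application we classify up to quasi-isometry the unbounded arc complexes of surfaces with marked points on the boundary, in complexity at least two.
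\end{abstract}

\section{Introduction}
The \emph{arc complex} $A(S)$ of a punctured surface has a vertex for each isotopy class of essential arcs between punctures, and a simplex for each family of disjoint arcs. It goes back to Harer \cite{Har}, and it is Gromov hyperbolic by a theorem of Masur--Schleimer \cite{MS}. Its simplicial symmetries are well understood. Irmak--McCarthy \cite{IM} showed that its injective self-maps come from homeomorphisms. Disarlo \cite{Dis} allowed marked points on the boundary, and showed that every isomorphism between two arc complexes comes from a homeomorphism between the surfaces. Aramayona--Koberda--Parlier \cite{AKP} classified injective maps between flip graphs, and Shinkle \cite{Shi} and Sadanand--Shinkle \cite{SS} found finite subcomplexes that are already rigid.

All these results concern simplicial maps. In this paper we replace isomorphisms by quasi-isometries of the $1$-skeleton. For curve complexes this was done by Rafi--Schleimer \cite{RS}. Their theorem covers the arc complex of a punctured sphere, which is quasi-isometric to the curve complex \cite{KP}. In positive genus the natural map between the two complexes collapses unbounded sets, and Disarlo--Pan--Randecker--Tang \cite{DPRT} asked whether the arc graph is quasi-isometrically rigid. To our knowledge this was not known for any surface of positive genus.

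We write $S_{g,n}$ for the closed orientable surface of genus $g$ with $n$ punctures, and $\xi=3g-3+n$ for its complexity. The surfaces $S,S'$ always have $n\ge1$ and $\xi\ge1$; otherwise the arc complex is finite. We first ask whether the large-scale geometry of $A(S)$ remembers $S$. It does, with one exception.

\begin{theorem}\label{thm1}
If $A(S)$ and $A(S')$ are quasi-isometric, then either $S$ and $S'$ are homeomorphic or $\{S,S'\}=\{S_{0,4},S_{1,1}\}$.
\end{theorem}

We then ask whether the quasi-isometries themselves are geometric.

\begin{theorem}\label{thm2}
Suppose that $S$ is not one of $S_{0,4}$, $S_{1,1}$, $S_{1,2}$, $S_{2,1}$, $S_{2,2}$. Then every quasi-isometry $A(S)\to A(S')$ is at bounded distance from the map induced by a homeomorphism $S\to S'$, unique up to isotopy. In particular, the quasi-isometry group of $A(S)$ is the extended mapping class group of $S$.
\end{theorem}

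The arc complexes of $S_{0,4}$ and $S_{1,1}$ are quasi-isometric to the Farey graph, hence to a tree of infinite valence. So the exception in Theorem~\ref{thm1} is necessary, and Theorem~\ref{thm2} is false for these two surfaces. We do not know whether Theorem~\ref{thm2} holds for $S_{1,2}$, $S_{2,1}$ and $S_{2,2}$.

Our results apply to the ciliated surfaces $(S,\p)$ of \cite{Dis}, which have genus $g$, $s$ punctures and $b\ge1$ boundary components carrying marked points. If a boundary component carries two or more marked points, then $A(S,\p)$ has finite diameter whenever it is connected: slide the ends of an arc off one of these points. So we consider one marked point on each component. Let $S^\bullet=S_{g,b+s}$ be obtained by collapsing each boundary component to a puncture.

\begin{corollary}\label{cor}
Let $(S,\p)$ and $(S',\p')$ be ciliated surfaces with one marked point on each boundary component, and with $\xi(S^\bullet),\xi(S'^\bullet)\ge2$. Their arc complexes are quasi-isometric if and only if $g=g'$ and $b+s=b'+s'$. If $b+s\ge2$ and $S^\bullet\ne S_{1,2},S_{2,2}$, then every quasi-isometry between them is induced, up to bounded distance, by a homeomorphism $S^\bullet\to S'^\bullet$.
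\end{corollary}

Our starting point is an idea of \cite{RS}: a short path has small projection to a subsurface, provided it avoids the vertices that miss the subsurface. In the curve complex these vertices form a bounded set. In the arc complex they form a \emph{wall}, which may be unbounded. We show that walls of small asymptotic dimension can be avoided at bounded cost. This is a coarse separation argument in the tradition of Schwartz \cite{Sch}, and it rests on Gabai's connectivity theorem \cite{Gab}; Kopreski \cite{Kop} used lamination spaces in a related way to bound asymptotic dimension from below. We deduce that quasi-isometries preserve small walls, and so descend to the graph in which these walls are coned off (see \cite{BHS3,GHPRS} for other descent theorems). Repeating this, we reach walls that are curve graphs of planar subsurfaces. There \cite{RS} provides homeomorphisms, which we compare on overlaps. In genus one we also use a theorem of Kida \cite{Kid}.

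In Section~\ref{s2} we fix notation, introduce walls and show how to avoid them. In Section~\ref{s3} we prove a series of invariance lemmas and Theorem~\ref{thm1}. In Section~\ref{s4} we prove Theorem~\ref{thm2} and Corollary~\ref{cor}.

\section{Large-scale geometry of arc complexes}\label{s2}

\subsection{Topological set-up}
A \emph{domain} of $S$ is an isotopy class of connected essential subsurfaces other than a pair of pants. The surface $S$ and the annuli about essential curves are domains. We write $U\subset V$ if $U$ can be isotoped into $V$. We use the curve graphs $C(U)$, the projections $\pi_U$ and the distances $d_U$ of Masur--Minsky \cite{MM}. A multicurve \emph{cuts} $U$ if its projection to $C(U)$ is non-empty. A \emph{witness} is a non-annular domain that contains all the punctures. The witnesses are exactly the domains met by every arc, and no two of them are disjoint.

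Let $G$ be the mapping class group of $S$, and let $G_U$ be the subgroup generated by the Dehn twists about curves in $U$, boundary curves included. Fix a marking $\mu$, and put $\pi_U(x)=\pi_U(x\mu)$ for $x\in G$. We write $N_R(Y)$ for the $R$-neighborhood of a set $Y$.

We will use the following theorems. In them, boundary components are treated as punctures.

\begin{theorem}[Rafi--Schleimer \cite{RS}]\label{RS}
Let $\xi(\Sigma)\ge2$. If $C(\Sigma)$ and $C(\Sigma')$ are quasi-isometric, then $\Sigma$ and $\Sigma'$ are homeomorphic, or they form one of the pairs $\{S_{0,5},S_{1,2}\}$, $\{S_{0,6},S_{2,0}\}$. Every quasi-isometry of $C(\Sigma)$ is at bounded distance from an automorphism. By \cite{Iva,Kor,Luo}, this automorphism is induced by a homeomorphism if $\Sigma\ne S_{1,2}$.
\end{theorem}

\begin{theorem}[Klarreich \cite{Kla}, Gabai \cite{Gab}]\label{Gab}
The Gromov boundary of $C(\Sigma)$ is the ending lamination space $\EL(\Sigma)$. If $\xi(\Sigma)\ge2$, this space is $(\xi(\Sigma)-2)$-connected.
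\end{theorem}

\begin{theorem}[Bestvina--Bromberg \cite{BB}]\label{BB}
For $k\ge4$ we have $\asdim C(S_{0,k})\le k-3$.
\end{theorem}

\begin{theorem}[Kida \cite{Kid}]\label{Kid}
For $n\ge3$, every automorphism of the complex of separating curves of $S_{1,n}$ is induced by a homeomorphism.
\end{theorem}

\subsection{Coned-off graphs and their walls}
Fix representatives $U_1,\dots,U_k$ for the $G$-orbits of domains. A set $\W$ of domains is \emph{admissible} if it is $G$-invariant, it contains $S$, and $U\in\W$, $U\subset V$ imply $V\in\W$. Let $X_\W$ be the Cayley graph of $G$ with respect to a finite generating set together with the subgroups $G_{U_i}$ for $U_i\notin\W$.

Up to quasi-isometry, $X_\W$ is a factored space of the marking graph. It is therefore hierarchically hyperbolic, with the curve graphs of the members of $\W$ \cite[Proposition 2.4]{BHS1}. We use the following consequences; see \cite{BHS2} for the first three and \cite[\S2]{BHS3} for the last.
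\begin{itemize}
\item[(H1)] For every large threshold, $d(x,y)$ agrees, up to additive and multiplicative constants, with the sum of the terms $d_V(x,y)$, $V\in\W$, that exceed the threshold. In particular the maps $\pi_V$ are uniformly coarsely Lipschitz, and $d(x,y)$ is bounded in terms of $\sup_{V\in\W}d_V(x,y)$.
\item[(H2)] Any two points are joined by a uniform quasi-geodesic that projects to a uniform unparametrized quasi-geodesic in every $C(V)$, $V\in\W$.
\item[(H3)] Let $b_V\in C(V)$ be given for all $V\in\W$. Suppose that any two of the $b_V$ are within $K$ of the projections of a single element of $G$. Then all the $b_V$ are within $K'=K'(K)$ of the projections of a single element. (The hypothesis gives the consistency conditions of the realization theorem, which involve two domains at a time.)
\item[(H4)] If no two members of $\W$ are disjoint, then $X_\W$ is hyperbolic.
\end{itemize}

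The graph $X_{\{S\}}$ is quasi-isometric to $C(S)$. If $\W_0$ is the set of all witnesses, then an orbit map is a quasi-isometry $X_{\W_0}\to A(S)$. Indeed, $G$ acts on the connected graph $A(S)$ with finitely many orbits of edges. The stabilizer of an arc is virtually a product of commuting groups $G_U$ with $U\notin\W_0$, and each such $G_U$ fixes an arc. We identify $A(S)$ with $X_{\W_0}$.

For a domain $U$ put
\[P(U)=\{x\in G: x^{-1}U\in\{U_1,\dots,U_k\}\}.\]
Coarsely, this is the set of markings that contain $\partial U$. If $U\notin\W$, we call $P(U)\subset X_\W$ the \emph{wall} of $U$. Recall that if $f\in G_U$ and $V\not\subset U$, then $d_V(x,fx)$ is bounded independently of $f$, and the bound is uniform for $x\in P(U)$.

\begin{lemma}\label{walls}
Let $\W$ be an admissible set of witnesses. The following holds in $X=X_\W$, with uniform constants.
\begin{enumerate}
\item For any domain $U$, each of $d(x,P(U))$ and $\sup\{d_V(x,\partial U): V\in\W \text{ is cut by }\partial U\}$ is bounded in terms of the other.
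\item Let $U\notin\W$. If no member of $\W$ is disjoint from $U$, then $P(U)$ is bounded. Otherwise the component $W(U)$ of $S\setminus U$ containing the punctures lies in $\W$, its complement is a domain, and $P(U)$ is at bounded Hausdorff distance from $P(W(U))$.
\item Let $W\in\W$. Then $P(W)$ is quasi-convex, $G_W$ acts coboundedly on it, and $\EL(W)$ embeds equivariantly in $\partial P(W)$. If $\W$ contains no proper subdomain of $W$, then $\pi_W\colon P(W)\to C(W)$ is a quasi-isometry.
\item There is $r_0$ such that, for $U\notin\W$, the ends of a path of length $L\geq 1$ outside $N_{r_0}(P(U))$ satisfy $d_U\le r_0L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\partial U$ cuts $V$, then $\pi_V(P(U))$ is close to $\pi_V(\partial U)$. Conversely, every $x$ has a gate $y\in P(U)$, with $d_V(x,y)$ bounded for all $V$ not cut by $\partial U$ \cite[\S3]{BKMM}. Now apply (H1).

(2) A member of $\W$ cannot lie in $U$. So it is not cut by $\partial U$ exactly when it is disjoint from $U$, that is, when it lies in $W(U)$. The statements about $P(U)$ follow from (1) and (H1). The complement of $W(U)$ is connected and contains $U$. It is $U$ itself if $U$ is a nonseparating annulus, and has positive genus if $U$ is a separating annulus. So it is never a pair of pants.

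(3) By (1), a path as in (H2) between points of $P(W)$ stays close to $P(W)$. So $P(W)$ is quasi-convex, and $\pi_W$ sends its geodesics to unparametrized quasi-geodesics. By \cite[Theorem 3.2]{DT}, $\partial C(W)$ is then homeomorphic to the set of points of $\partial P(W)$ whose rays have unbounded projection to $C(W)$. The other claims hold because only the domains $V\subset W$ contribute to (H1) on $P(W)$.

(4) Consider an edge from $x$ to $xs$. The distance $d_U(x,xs)$ is uniformly bounded unless $s\in G_{U_i}$ with $U_i\notin\W$ and $U\subset xU_i$. The group $G_{U_i}$ has finitely many orbits of domains in $U_i$. So in the latter case $xG_{U_i}$ comes uniformly close to $P(U)$, and hence so does $x$.
\end{proof}

\subsection{Cubes and detours}
A continuous map defined on a cube is \emph{spread} in a coordinate direction if it is non-constant on every connected set that meets both faces orthogonal to that direction.

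\begin{lemma}\label{cubes}
Let $\xi=\xi(\Sigma)\ge2$.
\begin{enumerate}
\item Some map from a cube of dimension $\xi-1$ to $\EL(\Sigma)$ is spread in all directions.
\item Let $1\le D\le\xi-2$, and let $O_0,O_1\subset\EL(\Sigma)$ be non-empty and open. Some map $F\colon[0,1]\times[0,N]^D\to\EL(\Sigma)$ is spread in the last $D$ directions and sends $\{i\}\times[0,N]^D$ into $O_i$ for $i=0,1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be an ordered multicurve with $k\le\xi-1$ components. Its Dehn twists generate a group $\mathbb Z^k$. A \emph{$\sigma$-flat} is a continuous $\mathbb Z^k$-equivariant map $\mathbb R^k\to\EL(\Sigma)$. Working cell by cell and using Theorem~\ref{Gab}, we see that $\sigma$-flats exist, and that any two are equivariantly homotopic if $k\le\xi-2$.

Annular projections are locally bounded on $\EL(\Sigma)$, by the bounded geodesic image theorem \cite{MM}. So they are bounded on the image of a fundamental domain. It follows that, for a flat or an equivariant homotopy, the twisting of the image of $u$ about the $i$-th curve is $u_i$ up to bounded error. Hence points with the same image have boundedly close $u$-coordinates. Restricting a flat with $k=\xi-1$ to a large cube gives (1).

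For (2), we first put a flat with $D$ curves inside a given open set $O$. Take any such flat, and another curve $c$ disjoint from its curves. The twisting about $c$ is bounded on the flat, so the flat misses an open set. Choose a pseudo-Anosov map with repelling point in that open set and attracting point in $O$. A high power of it carries the flat into $O$.

Choose flats in $O_0$ and $O_1$. Since the pants graph is connected, their multicurves are joined by a sequence of moves of the following kind: replace the $i$-th curve of $\sigma$ by a new curve $c$ disjoint from $\sigma$. Given such a move, let $\Psi$ be a $(\sigma,c)$-flat. Then
\[(t,u)\mapsto\Psi\big(u_1,\dots,(1-t)u_i,\dots,u_D,\ tu_i\big)\]
is a homotopy from a flat for the old multicurve to a flat for the new one. Here too, points with the same image have boundedly close $u$-coordinates.

Alternating these homotopies with equivariant ones, we get a map $F$ on $[0,1]\times\mathbb R^D$ that joins the two flats, up to reordering the coordinates of the second. Suppose it consists of $\ell$ homotopies, and let $C$ be the bound on the $u$-coordinates. On a connected set where $F$ is constant, each $u_i$ varies by at most $\ell C$. Take $N>\ell C$.
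\end{proof}

Recall that $\asdim Y\le D$ if there is a function $B$ with the following property: for every $\kappa$, the set $Y$ can be colored with $D+1$ colors so that each monochromatic chain with steps at most $\kappa$ has diameter at most $B(\kappa)$. A family of subsets of a hyperbolic graph is \emph{$D$-small} if its members are uniformly quasi-convex and have $\asdim\le D$ with a common function $B$.

\begin{definition}
A hyperbolic graph $X$ is \emph{$D$-solid} if $\asdim X>D$ and the following holds. For every $D$-small family $\Y$ and every $r$ there is $R$ such that any $x,y\in X$ admit a number $L=L(x,y)$ with this property: if $Y\in\Y$ and $x,y\notin N_R(Y)$, then a path of length at most $L$ joins $x$ to $y$ outside $N_r(Y)$.
\end{definition}

Being $D$-solid is a quasi-isometry invariant. It is important that $R$ does not depend on $x,y$, and that $L$ does not depend on $Y$.

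\begin{proposition}\label{solid}
Let $\W$ be an admissible set of witnesses and $X=X_\W$. Then $\asdim P(W)\ge\xi(W)$ for every $W\in\W$, and $X$ is $D$-solid for $1\le D\le\xi(S)-2$.
\end{proposition}

\begin{proof}
Let $\delta$ be a hyperbolicity constant for Gromov products on $X\cup\partial X$. We first turn a map $F\colon Q\to\partial X$, defined on a cube, into a box in $X$ with one more dimension. Two points of a grid are adjacent if each coordinate differs by at most one step.

Fix a vertex $o$. There is $c_0$ such that, in every fine enough grid on $Q$, a path crossing $Q$ in a spread direction contains points $u,u'$ with $(F(u)|F(u'))_o\le c_0$. Otherwise a Hausdorff limit of such paths would be a connected set on which $F$ is constant.

Given $T$, take $t_0$ much larger than $c_0+T$. Take a grid so fine that the images of adjacent points have Gromov product much larger than $t_0+T$. For each grid point $u$, choose a geodesic from $o$ to a vertex very close to $F(u)$. For integers $t\in[t_0,t_0+T]$, let $\Gamma(u,t)$ be its vertex at distance $t$ from $o$. Then $\Gamma$ sends adjacent points to points at distance at most $\kappa=\kappa(\delta)$. Moreover, a path that crosses the box in a spread direction or in the $t$-direction has image of diameter at least $T$.

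We now use the Hex theorem \cite{Gal}: if the points of a box are colored with one color for each direction, then some monochromatic path crosses the box in the direction of its color.

If $\xi(W)\ge2$, apply this construction to Lemma~\ref{cubes}(1), with $\EL(W)\subset\partial P(W)$. We obtain boxes of dimension $\xi(W)$ in a fixed neighborhood of $P(W)$, with $T$ arbitrarily large. So $\xi(W)$ colors do not suffice, and $\asdim P(W)\ge\xi(W)$. If $\xi(W)=1$, it is enough that $P(W)$ is unbounded and quasi-convex. In particular $\asdim X>D$.

Now let $\Y$ and $r$ be given. Fix distinct $\lambda_+,\lambda_-\in\EL(S)\subset\partial X$, and put $c=(\lambda_+|\lambda_-)_1+10\delta$. For a vertex $x$ let
\[O_\pm(x)=\{w\in X\cup\partial X:(w|x\lambda_\pm)_x>c\}.\]
If $x\notin N_R(Y)$ and $R$ is large, then quasi-convexity gives $(z|z')_x>c$ for all $z,z'\in Y$. Hence, for one of the two signs, $(w|z)_x\le c$ for all $w\in O_\pm(x)$ and $z\in Y$. Otherwise a chain of five products larger than $c$ would join $x\lambda_+$ to $x\lambda_-$, contradicting the choice of $c$. For this sign, every geodesic from $x$ to a vertex of $O_\pm(x)$ stays at distance at least $R-2c$ from $Y$. Fix $R>r+2c$ large enough for all this.

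Given $x$ and $y$, consider the four choices of signs. For each, Lemma~\ref{cubes}(2) gives a box of dimension $D+2$ whose two faces in the first direction lie in $O_\pm(x)$ and $O_\pm(y)$. We choose $T$ larger than the bound on monochromatic $\kappa$-chains in the sets $N_{r+\kappa}(Y)$, $Y\in\Y$. These four boxes do not depend on $Y$.

Given $Y$, use the box with the appropriate signs. Color the points mapped into $N_{r+\kappa}(Y)$ with $D+1$ colors, as in the definition of $\asdim$, and assign these colors to the last $D+1$ directions. Give all other points the color of the first direction. By the choice of $T$, the Hex theorem yields a path of this last color. Join its consecutive images by geodesics, and join its ends to $x$ and $y$ by geodesics. The result avoids $N_r(Y)$, and its length is bounded in terms of the four boxes.
\end{proof}

\section{Proof of Theorem 1.1}\label{s3}
We show in turn that quasi-isometries preserve walls of small dimension, certain planar witnesses, and nonseparating curves. Objects associated with $S'$ carry a prime.

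\subsection{Invariance of thin walls}\label{ss31}
Let $\W,\W'$ be admissible sets of witnesses, and suppose that $X=X_\W$ and $X'=X_{\W'}$ are $D$-solid. Let $q\colon X\to X'$ be a quasi-isometry, with quasi-inverse $\bar q$. A constant is \emph{uniform} if it depends only on the graphs and on the constants of $q$ and $\bar q$.

A domain $U\notin\W$ is \emph{thin} if its wall has $\asdim\le D$, and \emph{thick} otherwise. The walls of thin domains form a $D$-small family, since there are finitely many orbits. If $U\subset V$ are both outside $\W$, then $P(V)$ lies in a neighborhood of $P(U)$ by Lemma~\ref{walls}. So the union of $\W$ and the thin domains is admissible. Let $\hat X$ be the associated graph, and define $\hat X'$ in the same way. Unless we say otherwise, distances are measured in $X$ and $X'$.

\begin{lemma}[Lifting]\label{lift}
After moving their values a uniformly bounded distance, $q$ and $\bar q$ are also uniform quasi-isometries between $\hat X$ and $\hat X'$, quasi-inverse to each other.
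\end{lemma}

\begin{proof}
For thin $U'$ put $Y_{U'}=\bar q(P(U'))$. Let $\Y$ be a $G$-invariant $D$-small family containing these sets and the thin walls of $X$. We will use the following observation.
\begin{itemize}
\item[$(*)$] If $Z\subset X$ has $\asdim Z>D$, then for every $R$ there is a finite $F\subset Z$ such that no translate $xF$ lies in a set $N_R(Y)$, $Y\in\Y$.
\end{itemize}
Otherwise all finite subsets of $Z$ could be colored with the same bounds, and by a diagonal argument so could $Z$.

By Lemma~\ref{walls}(4), there is $r$ such that $\pi_{U'}\circ q$ changes by a uniformly bounded amount along each edge outside $N_r(Y_{U'})$. Let $R\ge r$ be given by solidity. Since $\Y$ is $G$-invariant, for any $f_1,f_2\in G$ there is a constant $L(f_1,f_2)$ such that, for all $x\in G$ and all thin $U'$,
\begin{equation}\label{detour}
xf_1,\,xf_2\notin N_R(Y_{U'})\quad\Longrightarrow\quad d_{U'}\big(q(xf_1),q(xf_2)\big)\le L(f_1,f_2).
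\end{equation}

Apply $(*)$ twice to $Z=X$, the second time with a larger radius, and multiply the two sets. We get a finite $F\subset G$ such that every $xF$ has a point outside $N_R(Y_1)\cup N_R(Y_2)$, for any $Y_1,Y_2\in\Y$. For thin $U'$ define
\[b_{U'}(x)=\pi_{U'}(q(xf)),\qquad\text{where } f\in F\text{ and } xf\notin N_R(Y_{U'}).\]
By \eqref{detour}, this is well defined up to uniform error. For $V'\in\W'$ define $b_{V'}(x)=\pi_{V'}(q(x))$. Any two of these coordinates are close to the projections of a single point $q(xf)$. By (H3) in $\hat X'$, they are all close to the projections of a point $\hat q(x)$. By (H1) in $X'$, this point is uniformly close to $q(x)$.

We claim that $\hat q\colon\hat X\to\hat X'$ is coarsely Lipschitz. By (H1), it suffices to bound the change of each coordinate along an edge of $\hat X$ from $x$ to $xs$. This is also an edge of $X$, so the coordinates in $\W'$ change boundedly. Let $U'$ be thin. If $s$ belongs to the finite generating set, use \eqref{detour}.

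Otherwise $s\in G_{U_i}$ with $U_i$ thick. Put $W=W(U_i)$. The subset $G_W$ of $X$ is at finite Hausdorff distance from $P(U_i)$, so it has $\asdim>D$. By $(*)$ there is $f$, in a fixed finite subset of $G_W$, with $xf\notin N_{R+1}(Y_{U'})$. Since $s$ and $f$ commute, $xsf=xfs$ is at distance at most $1$ from $xf$. So $d_{U'}(q(xf),q(xsf))$ is bounded. By \eqref{detour}, these two projections are close to $b_{U'}(x)$ and $b_{U'}(xs)$. This proves the claim.

Modify $\bar q$ in the same way, and let $\Psi\colon G\to G$ be the composition of the two new maps. It is coarsely Lipschitz on $\hat X$, and it moves points a uniformly bounded distance $K$ in $X$. Given $x$ and a thin domain $U$, use $(*)$ to choose $f$ in a fixed finite set with $d(xf,P(U))>K+r_0$. By Lemma~\ref{walls}(4), $d_U(xf,\Psi(xf))$ is bounded. Since $\pi_U$ and $\Psi$ are coarsely Lipschitz on $\hat X$, so is $d_U(x,\Psi(x))$. By (H1), $\Psi$ is close to the identity of $\hat X$. The same holds for the other composition.
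\end{proof}

From now on, $q$ and $\bar q$ are modified in this way whenever thin domains are involved. Such a modification does not affect our conclusions.

\begin{lemma}[Thin wall invariance]\label{thin}
If $U$ is thin and $P(U)$ is unbounded, then $q(P(U))$ lies in a uniform neighborhood of $P(U')$ for some thin $U'$.
\end{lemma}

\begin{proof}
After translating, assume $1\in P(U)$. Put $W=W(U)$, so that $G_W$ is uniformly dense in $P(U)$. Let $f\in G_U$ act loxodromically on $C(U)$. The sequence $f^N$ is bounded in $X$ and tends to infinity in $\hat X$. By Lemma~\ref{lift} and (H1), there are thin domains $U'_N$ with $d_{U'_N}(q(1),q(f^N))\to\infty$.

Let $x\in G_W$. The word distance from $f^N$ to $f^Nx=xf^N$ does not depend on $N$. Therefore
\[d_{U'_N}\big(q(x),q(xf^N)\big)\to\infty.\]
But $q(x)$ and $q(xf^N)$ are uniformly close in $X'$. By Lemma~\ref{walls}(4), there is a uniform $K_1$ such that $q(x)\in N_{K_1}(P(U'_N))$ for all $N\ge N(x)$.

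It remains to find one $N$ that works for all $x$. Choose a uniform $K_2$ such that $\pi_V(N_{K_1}(P(U')))$ has diameter at most $K_2$ whenever $V\in\W'$ is cut by $\partial U'$. Let $\mathcal V$ be the set of $V\in\W'$ for which $\pi_V(q(G_W))$ has diameter larger than $K_2$. Each $V\in\mathcal V$ is not cut by $\partial U'_N$ for large $N$. The subsurface filled by $\mathcal V$ is filled by finitely many of its members. So we can fix $N\ge N(1)$ such that $\partial U'_N$ cuts no member of $\mathcal V$.

If $V\in\W'$ is cut by $\partial U'_N$, then $\pi_V(q(G_W))$ has diameter at most $K_2$. It also contains $\pi_V(q(1))$, which is uniformly close to $\pi_V(\partial U'_N)$. Lemma~\ref{walls}(1) completes the proof.
\end{proof}

\subsection{Invariance of patches}
\begin{definition}
A \emph{patch} is a planar witness whose complement is a domain. We write $\Pi(S)$ for the set of complexities of the patches of $S$.
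\end{definition}

A patch with $b$ boundary components has complexity $n+b-3$. Its complement has genus $g-b+1$ and $b$ boundary components. Every witness contained in a patch is a patch, since each piece removed is planar, has no punctures, and so is attached to the complement. It follows that $\Pi(S)$ is either empty or an interval of integers starting at $\max(1,n-2)$.

We now cone off walls in stages. Recall that $\W_0$ is the set of all witnesses, and write $X_D=X_{\W_D}$. For $D\ge1$, call $U\notin\W_{D-1}$ \emph{thin at stage $D$} if its wall in $X_{D-1}$ has $\asdim\le D$. Let $\W_D$ consist of the members of $\W_{D-1}$ that are not disjoint from any domain thin at stage $D$. This set is admissible.

For the rest of the paper, $q\colon X_0\to X'_0$ is a quasi-isometry, and $\xi_*=\max(\xi(S),\xi(S'))$.

\begin{lemma}\label{stages}
The following holds.
\begin{enumerate}
\item If $U$ is thin at stage $D$ and its wall is unbounded, then $\xi(W(U))\le D$. So $\W_D$ contains all witnesses of complexity greater than $D$.
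\item If $W$ is a patch of complexity $D$, then $\W_{D-1}$ contains $W$ and none of its proper subdomains. The domain $S\setminus W$ is thin at stage $D$, so $W\notin\W_D$.
\item If $1\le D\le\xi_*-2$, then $X_{D-1}$ and $X'_{D-1}$ are $D$-solid, and $q\colon X_D\to X'_D$ is a quasi-isometry.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Proposition~\ref{solid}. For (2), argue by induction. The witnesses properly contained in $W$ are patches of smaller complexity, so they have been removed. Hence the wall of $S\setminus W$ in $X_{D-1}$ is quasi-isometric to $C(W)$, and Theorem~\ref{BB} applies.

For (3), assume by induction that $q\colon X_{D-1}\to X'_{D-1}$ is a quasi-isometry. One of the two graphs is $D$-solid by Proposition~\ref{solid}, hence both are. The ends of a new edge of $X_D$ lie uniformly close, in $X_{D-1}$, to a common unbounded thin wall. By Lemma~\ref{thin}, their images lie close to a common thin wall, and that wall is uniformly bounded in $X'_D$. So $q\colon X_D\to X'_D$ is coarsely Lipschitz, and the same holds for $\bar q$.
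\end{proof}

The next lemma will identify the image of a patch.

\begin{lemma}\label{twist}
Let $\W$ be an admissible set of witnesses and $W\in\W$. Suppose that $P(W)\subset X_\W$ is quasi-isometric to $C(\Sigma)$, with $\xi(\Sigma)\ge2$. Then $\W$ contains no proper subdomain of $W$.
\end{lemma}

\begin{proof}
We may assume $\Sigma\ne S_{1,2}$, since $C(S_{1,2})\cong C(S_{0,5})$. Suppose that $V\in\W$ is a proper subdomain of $W$. Let $c$ be a component of $\partial V$ that is essential in $W$. The twist $T_c$ acts on $P(W)$ and fixes the infinite set $\EL(V)\subset\partial P(W)$ pointwise. By Theorem~\ref{RS}, it corresponds to a mapping class of $\Sigma$ fixing infinitely many ending laminations. Such a class has finite order. So a non-zero power of $T_c$ acts trivially on $\partial P(W)\supset\EL(W)$, which is false.
\end{proof}

\begin{lemma}[Patch invariance]\label{patch}
Let $1\le D\le\xi_*-2$. There is a bijection $W\mapsto W'$ between the patches of complexity $D$ in $S$ and in $S'$, such that $q(P(W))$ is at uniformly bounded Hausdorff distance from $P(W')$ in $X'_{D-1}$. If $D\ge2$, there is a homeomorphism $h_W$ between the interiors of $W$ and $W'$ such that $\pi_{W'}\circ q$ and $h_W\circ\pi_W$ are at bounded distance on $P(W)$.
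\end{lemma}

\begin{proof}
Let $W$ be a patch of complexity $D$. By Lemmas~\ref{thin} and~\ref{stages}, $q(P(W))$ lies near $P(W')$, where $W'=W(U')$ for some thin $U'$, and $\xi(W')\le D$. In the same way, $\bar q(P(W'))$ lies near $P(W'')$ with $\xi(W'')\le D$. Thus $P(W)$ lies near $P(W'')$. Since $\pi_W(P(W))$ is unbounded, $\partial W''$ does not cut $W$. So $W\subset W''$, and $W=W''$ by complexity. This gives the bound on the Hausdorff distance.

The complement of $W'$ is a domain by Lemma~\ref{walls}(2). It remains to show that $W'$ is planar of complexity $D$. If $D=1$, then $W'$ has a puncture and a boundary component, so it is a four-holed sphere.

Let $D\ge2$. Then $P(W')$ is quasi-isometric to $C(W)$. By Lemma~\ref{twist}, no proper subdomain of $W'$ lies in $\W'_{D-1}$, so $P(W')$ is also quasi-isometric to $C(W')$. By Theorem~\ref{RS}, either $W'$ is of the same type as $W$, or $D=2$ and $W'$ is a two-holed torus. In the second case, cut $W'$ along a nonseparating curve. This gives a witness of complexity $1$ with disconnected complement. It is not of the form $W(U')$, so it lies in $\W'_1$, a contradiction.

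Theorem~\ref{RS} now provides $h_W$, and $\bar q$ gives the inverse bijection.
\end{proof}

We do not know yet that $h_W$ distinguishes punctures from boundary components. The next proof does not need this.

\begin{lemma}[Overlaps]\label{overlap}
Let $2\le D\le\xi_*-2$, and let $W_1,W_2$ be patches of complexity $D$. Let $V$ be a proper subdomain of both, whose wall in $X_{D-1}$ is bounded. Then $h_{W_1}(V)=h_{W_2}(V)$. If $V$ is not an annulus, then $h_{W_1}$ and $h_{W_2}$ agree on the essential curves of $V$.
\end{lemma}

\begin{proof}
We work in $X_{D-1}$ and $X'_{D-1}$, where $V$ is thin. Write $h_j=h_{W_j}$ and $V'_j=h_j(V)$. By Lemma~\ref{stages}(2), $V'_j\notin\W'_{D-1}$.

Let $f$ range over the products of Dehn twists about essential curves of $V$, or about its core if $V$ is an annulus. Let $f_j=h_jfh_j^{-1}\in G'_{V'_j}$ be the corresponding product of twists in $S'$. For $x\in P(W_j)$, choose $x'\in P(W'_j)$ uniformly close to $q(x)$. Since $\pi_{W'_j}$ is a quasi-isometry on $P(W'_j)$, there is $K$, independent of $x$ and $f$, with
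\begin{equation}\label{equiv}
d\big(q(fx),f_jx'\big)\le K.
\end{equation}

We first show that $P(V'_j)$ is bounded. Choose $x\in P(W_j)$ far from $P(V)$. All the points $fx$ are equally far from it. By \eqref{equiv} and Lemma~\ref{walls}(4), $d_V(fx,\bar q(f_jx'))$ is bounded independently of $f$. So if $f$ is loxodromic on $C(V)$, the sequence $\pi_V(\bar q(f_j^Nx'))$ is unbounded.

By Lemma~\ref{lift}, $\pi_V\circ\bar q$ is coarsely Lipschitz for the word metric. So this sequence remains unbounded when $x'$ is replaced by any $y'\in G'$. If $y'\in P(V'_j)$, then all the points $f_j^Ny'$ are within distance $1$ of $y'$. Lemma~\ref{walls}(4) then forces $\bar q(y')$ to be uniformly close to the bounded set $P(V)$. Hence $P(V'_j)$ is bounded, and $V'_j$ is thin.

For $j=1,2$ choose $x_j\in P(W_j)$ with $x'_j$ so far from $P(V'_j)$ that all the points $f_jx'_j$ are far from the bounded set $P(V'_1)$. By \eqref{equiv} and Lemma~\ref{walls}(4), $d_{V'_1}(q(fx_j),f_jx'_j)$ is bounded independently of $f$. So is $d_{V'_1}(q(fx_1),q(fx_2))$, by Lemma~\ref{lift}. Therefore
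\[\sup_f\ d_{V'_1}(f_1x'_1,f_2x'_2)<\infty.\]
Taking powers of a loxodromic $f$, we see that $G'_{V'_2}$ has unbounded orbit projection to $C(V'_1)$. So $V'_1\subset V'_2$, and equality follows by symmetry.

If $V$ is not an annulus, the elements $f$ act coboundedly on $C(V)$. The last display then says that $h_2^{-1}h_1$ moves the vertices of $C(V)$ a bounded distance. So it fixes every ending lamination of $V$, and hence every curve.
\end{proof}

\subsection{Invariance of nonseparating curves and Theorem 1.1}
Let $\Sigma$ be a connected surface with a chosen boundary component $\partial$. A \emph{tether} is an arc from $\partial$ to a puncture. A \emph{loop} is a nonseparating arc with both ends on $\partial$. Ends may slide along $\partial$.

\begin{lemma}\label{tethers}
In each of the following cases, any two arcs of the given kind are joined by a sequence of such arcs, in which consecutive arcs are disjoint and have connected complement.
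\begin{enumerate}
\item Tethers, if $\Sigma$ has at least two punctures. Consecutive tethers can be chosen to end at different punctures.
\item Tethers to a fixed puncture, if $\Sigma$ has genus at least $1$.
\item Loops, if $\Sigma$ has genus at least $2$. Consecutive loops can be chosen so that their ends do not alternate on $\partial$.
\end{enumerate}
\end{lemma}

\begin{proof}
The usual surgery argument joins any two tethers to the same puncture by a sequence of successively disjoint ones. Let $e,e'$ be consecutive terms. Every component of their complement meets $\partial$. So any other puncture is reached by a tether disjoint from both, which gives (1). If the complement is disconnected and $\Sigma$ has positive genus, then one of the two components has positive genus. Insert between $e$ and $e'$ a tether that does not separate this component; this gives (2). Part (3) is the connectivity of the ordered arc complex \cite[Theorem A.1]{RW}.
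\end{proof}

\begin{lemma}[Nonseparating curve invariance]\label{nonsep}
Put $D=\max(2,n-1)$. Suppose that $D\le\xi_*-2$ and $D\in\Pi(S)$. Then $q$ is coarsely Lipschitz as a map $X_{\{S\}}\to X_{\{S'\}}$, that is, from $C(S)$ to $C(S')$.
\end{lemma}

\begin{proof}
The patches of complexity $D$ have $4$ boundary components if $n=1$, $3$ if $n=2$, and $2$ if $n\ge3$. So $g\ge3$ if $n\le2$, and $g\ge1$ in any case.

Fix a nonseparating curve $\gamma$. Let $\Sigma$ be $S$ cut along $\gamma$, with boundary components $\gamma_-$ and $\gamma_+$. Consider pairs $(e_-,e_+)$ of disjoint arcs in $\Sigma$, based on $\gamma_-$ and $\gamma_+$, of the following form:
\begin{itemize}
\item if $n\ge3$, two tethers to different punctures;
\item if $n=2$, a tether to the first puncture and a tether to the second;
\item if $n=1$, a tether $e_-$ and a loop $e_+$.
\end{itemize}
A regular neighborhood $V(e_-,e_+)$ of $\gamma\cup e_-\cup e_+$ is a four-holed sphere in which $\gamma$ is essential. It contains a puncture, so no witness is disjoint from it.

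A \emph{move} replaces one arc of a pair by a consecutive arc in the sense of Lemma~\ref{tethers}, applied to $\Sigma$ cut along the other arc. We use case (1) if $n\ge3$, case (2) for tethers if $n\le2$, and case (3) for loops. The three arcs involved in a move, together with $\gamma$, have a planar neighborhood with connected complement. For $n\le2$ this neighborhood is a five-holed sphere, and it is a patch. For $n\ge3$ it becomes a patch with two boundary components after adding tethers to the remaining punctures. So the two domains $V(e_-,e_+)$ related by a move lie in a common patch of complexity $D$.

Any two pairs are joined by moves. Indeed, join their arcs $e_+$ by Lemma~\ref{tethers} in $\Sigma$. Two consecutive arcs have connected complement, so some allowed tether $e_-$ is disjoint from both. For fixed $e_+$, any two choices of $e_-$ are joined by Lemma~\ref{tethers} in $\Sigma\setminus e_+$. The hypotheses on the genus hold because $g\ge3$ when $n\le2$.

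By Lemma~\ref{overlap}, the curve $h_W(\gamma)$ is the same for all patches $W$ of complexity $D$ containing a given $V(e_-,e_+)$. It is unchanged by a move, so it is a curve $\gamma'$ that depends only on $\gamma$. Fix one such patch $W$ and a point $x\in P(W)$. For $f\in G_\Sigma$ we get $\gamma'=h_{fW}(\gamma)\subset(fW)'$. By Lemma~\ref{patch}, $q(fx)$ is uniformly close to $P((fW)')$. Hence its projection to $C(S')$ is uniformly close to $\gamma'$.

The same bound holds for all translates of $(\gamma,W,x)$. So $q$ sends the left cosets of $G_\Sigma$ to uniformly bounded subsets of $C(S')$. The complement of a proper witness has no punctures, so it contains a nonseparating curve. Thus $G_U$ is conjugate into $G_\Sigma$ for every proper witness $U$. It follows that all edges of $X_{\{S\}}$ have uniformly bounded image.
\end{proof}

\begin{corollary}\label{descend}
Suppose that $g\ge2$ and $S\ne S_{2,1},S_{2,2}$. Then $q$ induces a quasi-isometry $C(S)\to C(S')$.
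\end{corollary}

\begin{proof}
The number $D=\max(2,n-1)$ lies in $\Pi(S)$ and satisfies $D\le\xi(S)-2$. So Lemma~\ref{nonsep} applies to $q$. By Lemma~\ref{patch}, the sets $\Pi(S)$ and $\Pi(S')$ agree up to $D$. So $D\in\Pi(S')$, and comparing minima gives $\max(1,n'-2)=D-1$. Hence $D=\max(2,n'-1)$, and Lemma~\ref{nonsep} also applies to $\bar q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If $\xi(S)=1$, then $A(S)$ is quasi-isometric to the Farey graph and has asymptotic dimension $1$. If $\xi(S)\ge2$, then $\asdim A(S)\ge2$ by Proposition~\ref{solid}. So we may assume that both surfaces have complexity at least $2$.

If $S$ has genus $0$, it has no proper witness, so $A(S)$ is quasi-isometric to $C(S)$. By Lemma~\ref{twist}, $S'$ has no proper witness either. So it has genus $0$, and Theorem~\ref{RS} applies. If one of the surfaces satisfies the hypothesis of Corollary~\ref{descend}, it has complexity at least $6$, and Theorem~\ref{RS} applies again.

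It remains to distinguish the surfaces $S_{1,n}$, $S_{2,1}$ and $S_{2,2}$ from each other. Suppose that $S'=S_{1,2}$ and $\xi(S)\ge3$. The proper witnesses of $S'$ are patches of complexity $1$, so $\W'_1=\{S'\}$. By Lemma~\ref{stages}, $X_1$ is quasi-isometric to $C(S')$, while $\W_1$ contains the complement of a nonseparating curve. This contradicts Lemma~\ref{twist}. For the other surfaces we have
\[\Pi(S_{1,n})=\{n-2,n-1\}\ \ (n\ge3),\qquad\Pi(S_{2,1})=\varnothing,\qquad\Pi(S_{2,2})=\{1\}.\]
For any two distinct surfaces in this list, these sets differ in the range $[1,\xi_*-2]$. Lemma~\ref{patch} completes the proof.
\end{proof}

\section{Proof of Theorem 1.2}\label{s4}
By Theorem~\ref{thm1} we may assume that $S'=S$. For the surfaces under consideration, the extended mapping class group acts faithfully on $\EL(S)\subset\partial A(S)$. This gives uniqueness. We now construct the homeomorphism.

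\subsection{Genus different from one}
The map $q$ induces a quasi-isometry of $C(S)$. This is immediate in genus $0$, and it is Corollary~\ref{descend} in genus at least $2$. By Theorem~\ref{RS}, after composing with a homeomorphism we may assume that this quasi-isometry is at bounded distance from the identity. Then the boundary map of $q$ fixes $\EL(S)\subset\partial A(S)$ pointwise.

Fix three distinct laminations $\lambda_1,\lambda_2,\lambda_3$. Every $x\in G$ is uniformly close to the center of the ideal triangle with vertices $x\lambda_1,x\lambda_2,x\lambda_3$. The map $q$ fixes these vertices, so it moves $x$ a uniformly bounded distance.

\subsection{Genus one}
Let $S=S_{1,n}$ with $n\ge3$, and put $D=n-2=\xi(S)-2$. There are no witnesses of complexity less than $D$, so $X_{D-1}=X_0$. The patches of complexity $D$ are the discs containing all the punctures; we call them \emph{discs}. By Lemma~\ref{patch}, $q$ induces a permutation $W\mapsto W'$ of the discs.

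A separating curve either bounds a disc or separates the punctures. In the second case it is essential in infinitely many discs, and its wall is bounded. We will extend the map $\partial W\mapsto\partial W'$ to an automorphism $\phi$ of the complex of separating curves.

\paragraph{Step 1: the case $n\ge4$.}
If $\beta$ is essential in a disc $W$, put $\phi(\beta)=h_W(\beta)$. This does not depend on $W$, by Lemma~\ref{overlap} applied to the annulus about $\beta$. Two disjoint separating curves lie in a common disc, one of them possibly as its boundary. So $\phi$ is simplicial, and $\bar q$ provides its inverse.

\paragraph{Step 2: the case $n=3$.}
Now the discs are four-holed spheres, and Lemma~\ref{patch} provides no homeomorphisms. Let $\beta$ be a curve around two punctures, and let $W_1,\dots,W_k$ be distinct discs containing it, with $k\ge2$. We claim that the discs $W'_j$ have a common essential curve.

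Put $T=T_\beta$ and fix $z\in P(\beta)$. As in the proof of Lemma~\ref{thin}, there are thin domains $U'_N$ such that
\begin{equation}\label{large}
d_{U'_N}\big(q(x),q(T^Nx)\big)\to\infty\qquad\text{for every }x\in G,
\end{equation}
and the walls $P(U'_N)$ pass uniformly close to $q(z)$ for large $N$.

Suppose that $\partial W'_j$ cuts $U'_N$ for infinitely many $N$. For these $N$, the multicurve $\partial U'_N$ cuts $W'_j$. So the projections of the walls $P(U'_N)$ to $C(W'_j)$ stay in one bounded set. Choose $x\in P(W_j)$ far from the bounded set $P(\beta)$; all the points $T^Nx$ are equally far from it. Then $q(x)$ and $q(T^Nx)$ are close to $P(W'_j)$ and far from $q(z)$, hence far from $P(U'_N)$. By Lemma~\ref{walls}(4), both project to $C(U'_N)$ close to $\partial W'_j$. This contradicts \eqref{large}.

So for large $N$ and every $j$, the domain $U'_N$ is either disjoint from $W'_j$ or an annulus about an essential curve of $W'_j$. By Lemma~\ref{stages}(1), a thin domain is disjoint from at most one disc. So $U'_N$ is an annulus about a curve that separates the punctures. Such a curve is disjoint from no disc, and the claim follows.

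Two distinct discs share at most one essential curve, since two curves fill a four-holed sphere. Hence exactly one curve $\phi(\beta)$ is essential in $W'$ for all discs $W$ containing $\beta$. Again $\bar q$ provides an inverse. The only edges of the complex of separating curves join the boundary of a disc to a curve inside it. So $\phi$ is an automorphism.

\paragraph{Step 3: conclusion.}
By Theorem~\ref{Kid}, $\phi$ is induced by a homeomorphism. After composing with its inverse, $q$ sends $P(W)$ into $N_K(P(W))$ for every disc $W$, with $K$ independent of $W$.

Fix distinct discs $W_1,W_2$. Every witness is cut by $\partial W_1$ or by $\partial W_2$. By Lemma~\ref{walls}(1) and (H1), the intersection of any bounded neighborhoods of $P(W_1)$ and $P(W_2)$ is bounded. For every $x\in G$, both $x$ and $q(x)$ are uniformly close to $P(xW_1)$ and to $P(xW_2)$. So they are uniformly close to each other. This proves Theorem~\ref{thm2}.\qed

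\subsection{Surfaces with marked points on the boundary}
\begin{proof}[Proof of Corollary~\ref{cor}]
Collapsing the boundary gives a surjection $A(S,\p)\to A(S^\bullet)$ that does not increase distances. Paths lift with prescribed initial vertex: slide the ends of each new arc along the boundary to the marked points.

Suppose that $b+s\ge2$. The lifts of an arc with distinct ends $u,v$ differ by boundary twists at $u$ and $v$. The twist at $u$ fixes an essential arc disjoint from the given one, namely the arc based at $v$ that surrounds it and $u$. The same holds with $u$ and $v$ exchanged. So this fiber has diameter at most $4$. Every arc is disjoint from an arc with distinct ends, so all fibers have diameter at most $6$. The collapse is therefore a quasi-isometry, and Theorems~\ref{thm1} and~\ref{thm2} apply.

Suppose that $b=1$ and $s=0$. Each fiber is then a line, in which consecutive arcs differ by sliding one end around the boundary. The twisting $\tau$ about the boundary is coarsely Lipschitz on $A(S,\p)$, and it restricts to a uniform quasi-isometry from each fiber to $\mathbb Z$. By path lifting, $\tau$ and the collapse together give a quasi-isometry $A(S,\p)\to\mathbb Z\times A(S^\bullet)$. This product is not hyperbolic, so it is not quasi-isometric to a complex of the previous kind.

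Finally, the asymptotic cones of $A(S^\bullet)$ are geodesically complete trees that branch everywhere. By Kapovich--Kleiner--Leeb \cite{KKL}, a quasi-isometry between two such products induces a quasi-isometry between their hyperbolic factors. Theorem~\ref{thm1} gives $g=g'$.
\end{proof}

\end{document}
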